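# $L^p$ Curvature Bounds for Stable Minimal Surfaces in Arbitrary Codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish an a priori interior $L^p$ bound, for some $p>1$, on the second fundamental form of stable minimal surfaces in $\mathbb R^N$. The exponent and the bound are determined by $N$ and the area. Nothing is assumed about genus, orientability or multiplicity. No such estimate holds without stability, and for stable surfaces in higher codimension none holds with $p=2$. It follows that a limit of minimal surfaces with bounded area and index has $L^p$ curvature, and that all of its tangent cones are unions of planes.

## 1. Introduction

This paper concerns two-dimensional minimal surfaces in $\mathbb R^N$ which are stable but need not minimize area in any sense. We show that their curvature is controlled by their area, whatever the codimension.

**Theorem 1.1.** *Given $N\ge3$ and $\Lambda>0$, there are $p=p(N,\Lambda)>1$ and $C=C(N,\Lambda)$ with the following property. If $\Sigma$ is a smooth, properly immersed, stable minimal surface in $B_2\subset\mathbb R^N$ of area at most $\Lambda$, then*
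$$\int_{\Sigma\cap B_1}|A|^p\le C .$$

Two consequences apply to all surfaces of bounded Morse index.

**Corollary 1.2.** *If stability is replaced by the assumption that $\Sigma$ has index at most $I$, then $\int_{\Sigma\cap B_1}|A|^p\le C(N,\Lambda)(1+I)$ for some $p=p(N,\Lambda)>1$.*

**Corollary 1.3.** *Let $V$ be a varifold limit of properly immersed minimal surfaces in $B_2\subset\mathbb R^N$ with bounded area and index. Then in $B_1$, $V$ is a curvature varifold in the sense of* [Hut86]*, with second fundamental form in $L^p$ for some $p>1$. Every tangent cone of $V$ is a finite sum of planes with integer multiplicities.*

The exponent $1$ is critical for general minimal surfaces. Scherk's singly periodic surface, rescaled to have period $T$, has bounded area in $B_1$ and $\int_{B_1}|A|^p\sim T^{1-p}$. Rescalings of Karcher's saddle towers [Kar88] can converge to unions of half-planes which are not unions of planes. Our results exclude all such degenerations when the index is bounded. For instance, a properly immersed stable minimal surface in $\mathbb R^N$ with quadratic area growth has $\int_{B_\rho}|A|^p\le C\rho^{2-p}=o(\rho)$. If it is invariant under a translation, it is therefore flat.

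In $\mathbb R^3$, stable surfaces satisfy pointwise curvature estimates [Sch83, Ros06], and for stable hypersurfaces there is the theory of [SSY75, SS81, Wic14]. In higher codimension, the known integral estimates assume either a genus bound, so that Gauss–Bonnet applies, or a minimizing property. Lihn [Lih26] proved the sharp $L^2$ bound for area minimizers mod $2$ of every dimension. Liu [Liu20] showed that the $L^2$ bound fails for smooth area-minimizing integral currents, so $p=2$ is impossible in Theorem 1.1. Both papers motivate such estimates by their role in min-max theory, and Liu names the absence of a higher-codimension analogue of the estimates for stable hypersurfaces as a major obstacle.

What has been known for stable surfaces in higher codimension is of Bernstein type. Micallef [Mic84] proved holomorphicity for complete oriented parabolic surfaces in $\mathbb R^4$, and for complete surfaces of genus zero and finite total curvature in $\mathbb R^N$. Holomorphicity fails in general [AMP02], so we cannot rely on a classification of blow-ups. The singular set of any stationary integral varifold has codimension at least one [OAI26], but that theorem allows junctions and gives no a priori estimate.

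We do not obtain the optimal exponent. Our $p$ comes from compactness arguments, and we do not know whether every $p<2$ is admissible. The proof uses that $\Sigma$ is two-dimensional, and we work only in Euclidean space.

### 1.1. Sketch of the Proof

Fix a line with direction $e$, and write $x=ye+z$ with $z\perp e$. As in [Lih26], we measure the distance from a cone invariant along this line by the normal fields $e^\perp$ and $z^\perp$, which come from translations and dilations. Lihn applies the Jacobi equation to such fields one at a time. We couple them in the second variation, using the deformation $f(y)e+f'(y)z$, which stretches $\Sigma$ along the line and dilates it across the line by the same factor. This gives
$$\int_{B_1}|e^\perp|^2\le C\int_{B_3}\big(|z^\perp|^2+|z|^2|e^\perp|^2\big).\tag{1.1}$$
For a row of handles of size and spacing $T$, the left side is of order $T$ and the right side of order $T^2$. Inequality (1.1) is our only use of stability.

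The rest is an induction on the density, in which we repeatedly cover the points of highest density by smaller balls. A ball of radius $\rho$ contributes $\rho^{2-p}$ to the integral. Thus isolated points are harmless, while along a line or a plane we need a gain.

Near a union of half-planes we prove a dichotomy in the spirit of Simon [Sim93]. If the half-planes stay concurrent to first order, then (1.1) forces the symmetry defect to decay. If they do not, then along a definite part of the line the surface comes apart into pieces of lower density. The argument compares $\Sigma$ with no particular cone, so it is uniform in the angles and multiplicities.

Near a multiple plane we compare $\Sigma$ with a smooth minimal graph, an idea from [BDF25]. Either the distance to such graphs drops by an arbitrarily large factor, or Almgren's frequency function [Alm00] confines the points of highest density to curves, up to a negligible set. Along these curves the symmetry defect again decays.

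## 2. Preliminaries

Stability is not used in this section.

### 2.1. Notation

A *surface* is a smooth, properly immersed minimal surface without boundary in an open subset of $\mathbb R^N$. Sets such as $\Sigma\cap B$, and their components, are taken in the domain of the immersion. We write $\Sigma_{x,t}$ for the component of $\Sigma\cap B_t(x)$ containing $x\in\Sigma$. Integrals over $\Sigma$ are taken with respect to its area measure $\mu$, and $v^\top,v^\perp$ are the tangential and normal parts of a vector. Planes are identified with orthogonal projections.

We say that $\Sigma$ has *density ratios at most $\Theta$* in $U$ if $\mu(B_\rho(x))\le\Theta\pi\rho^2$ whenever $B_\rho(x)\subset U$. Such a bound is always in force, and constants may depend on it and on $N$. Surfaces converge as varifolds, and we pass to subsequences without comment.

Given a line with unit direction $e$, called the *axis*, and a point $x_0$ on it, we write $x=x_0+ye+z$ with $z\perp e$. We put $r=|z|$ and $\Pi=(y,r)$. With $e$ fixed and the axis passing through $x_0$, define
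$$Y(x_0,s)=\int_{B_s(x_0)}|e^\perp|^2,\qquad Z(x_0,s)=s^{-2}\int_{B_s(x_0)}|z^\perp|^2 .$$
Both quantities scale like an area and are at most $Cs^2$.

A *book* is a finite sum of half-planes with integer multiplicities and a common boundary line. If $\Sigma_i\to V$ and $Y\to0$, then $V$ is locally the product of a line with a locally finite network of segments [AA76]. If also $Z\to0$, then $V$ is a book with the given axis.

Let $S$ be a minimal graph of small slope, with nearest point projection $\pi_S$. Put $w=x-\pi_S(x)$ and $\tau=|T_x\Sigma-T_{\pi_S(x)}S|$. If $\Sigma\cap B_{2\rho}$ lies within $c\rho$ of $S$, and $\partial S$ is far from $B_{2\rho}$, then the tilt and height estimates of [BDF25, §2.2] give
$$\int_{B_\rho}\tau^2+\sup_{\Sigma\cap B_\rho}|w|^2\le C\rho^{-2}\int_{B_{2\rho}}|w|^2.\tag{2.1}$$

### 2.2. Heights and Large Tilt

**Lemma 2.1.** *Let $w$ be a smooth vector-valued function on $\Sigma\cap B_{2\rho}(x)$, let $0<t\le\rho$, and put*
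$$\mathcal I=\sup_{x'\in\Sigma\cap B_t(x)}\int_{B_\rho(x')}\frac{|\nabla w|(x'')}{|x''-x'|}\,d\mu(x'').$$

1. *The oscillation of $w$ on each component of $\Sigma\cap B_t(x)$ is at most $C\mathcal I$.*
2. *If $x\in\Sigma$ and $h>C\mathcal I$, then*
$$t^{-2}\mu(\Sigma_{x,t})\le\rho^{-2}\mu\big(B_\rho(x)\cap\{|w-w(x)|\le2h\}\big)+\mathcal I/h .$$

*Proof.* For Lipschitz $g\ge0$ and $s\le\rho$, the monotonicity formula with weight $g$ gives
$$s^{-2}\int_{B_s(x')}g\le\rho^{-2}\int_{B_\rho(x')}g+\frac12\int_{B_\rho(x')}\frac{|\nabla g|}{|x''-x'|}.$$
Take $g=(1-|w-w(x')|/h')_+$ with $h'>\mathcal I$, and let $s\to0$. Then $\{|w-w(x')|<h'\}$ has area at least $\rho^2$ in $B_{2\rho}(x)$. Hence $w(\Sigma\cap B_t(x))$ contains at most $C$ points which are $2h'$-separated, and (1) follows. For (2), take $x'=x$ and $s=t$, and let $g$ decrease linearly from $1$ to $0$ as $|w-w(x)|$ goes from $h$ to $2h$. ∎

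We use the Lipschitz approximation theorem of Almgren [Alm00] and Brakke [Bra78], in the form given by Menne [Men10]. Given an integer $Q$ and $L>0$, there are $\lambda,C>0$ with the following property. Let $\Sigma$ be sufficiently close in $B_8$ to a plane $P$ through the origin with multiplicity $Q$. Let $\mathcal B$ be the set of $x\in B_2$ such that the mean of $|T\Sigma-P|$ over some $B_\rho(x)$, $\rho<2$, exceeds $\lambda$. Then over the unit disc of $P$, $\Sigma$ differs from the graph of an $L$-Lipschitz $Q$-valued function by area at most $C\mu(\mathcal B)$. By the Besicovitch covering theorem,
$$\mu(\mathcal B)\le C\mu\big(B_4\cap\{|T\Sigma-P|>\lambda/2\}\big).\tag{2.2}$$

In dimension two this error is negligible compared with the tilt excess. The proof combines a logarithmic height bound (compare [KM17]) with Gehring's stopping time argument [Geh73].

**Proposition 2.2.** *Suppose $\Sigma_i\to Q|P|$ in an open set. Let $\tau_i$ be functions on $\Sigma_i$ such that $\tau_i-|T\Sigma_i-P|\to0$ locally uniformly and $\int\tau_i^2\le C\varepsilon_i^2$. Then the following hold on compact subsets.*

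1. $\int\tau_i^4=o(\varepsilon_i^2)$.
2. *Let $S_i\to P$ smoothly, and let $\pi_i$ be maps into $S_i$. Suppose they converge in $C^1$ to a retraction onto $P$ whose differential along $P$ is the orthogonal projection. Then, for uniformly bounded functions $\phi_i$ supported in a fixed compact set,*
$$\int(\phi_i\circ\pi_i)\,J\pi_i\,d\mu_i=Q\int_{S_i}\phi_i+o(\varepsilon_i^2).$$

*Here $J\pi_i$ is the Jacobian of $\pi_i$ on $\Sigma_i$.*

*Proof.* Write $\tau=|T\Sigma_i-P|$, and let $w$ be the height over $P$. Then $w$ is harmonic and $2|\nabla w|^2=\tau^2$. Fix a compact set $K$ and a small $\lambda>0$.

Since $\int\tau^2\to0$ locally, for large $i$ every $x\in K$ with $\tau(x)>\lambda$ has a radius $\rho=o(1)$ such that $\int_{B_\rho(x)}\tau^2=\lambda^2\rho^2$ and $\int_{B_{10\rho}(x)}\tau^2\le100\lambda^2\rho^2$. Split the integral in Lemma 2.1 at distance $\lambda\rho$, and apply Cauchy–Schwarz to the outer part. This shows that $w$ oscillates by at most $C\lambda\rho|\log\lambda|^{1/2}$ on each component of $\Sigma_i\cap B_{2\rho}(x)$.

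On each component, test $\Delta w=0$ with a cutoff times $w$ minus a constant. This gives
$$\lambda^2\rho^2\le C\lambda|\log\lambda|^{1/2}\int_{B_{2\rho}(x)}\tau .$$
The set where $\tau\le\nu:=c\lambda|\log\lambda|^{-1/2}$ can be absorbed on the left. Vitali's lemma then yields
$$\int_{K\cap\{\tau>\lambda\}}\tau^2\le C\nu|\log\nu|\int_{K'\cap\{\tau>\nu\}}\tau$$
for a slightly larger compact set $K'$.

Fix $\lambda_0$, with corresponding value $\nu_0$. Divide by $\nu|\log\nu|$ and integrate over $\nu\in[\nu_1,\nu_0]$. For large $i$,
$$\log\frac{|\log\nu_1|}{|\log\nu_0|}\int_{K\cap\{\tau>\lambda_0\}}\tau^2\le C\int_{K'\cap\{\tau>\nu_1\}}\tau^2\le C\varepsilon_i^2 .$$
As $\nu_1$ is arbitrary, $\mu_i(K\cap\{\tau>\lambda_0\})=o(\varepsilon_i^2)$ for every $\lambda_0>0$. This proves (1).

By (2.2), $\Sigma_i$ differs locally from a $Q$-valued graph of small Lipschitz constant by area $o(\varepsilon_i^2)$. On that graph $\pi_i$ preserves orientation and has degree $Q$. This proves (2). ∎

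### 2.3. Limiting Stress Identities

**Lemma 2.3.** *Let $\varepsilon_i\to0$.*

1. *Suppose $\Sigma_i\to Q|P|$, and let $S_i\to P$ be minimal graphs with $\int\tau^2\le C\varepsilon_i^2$. Assume that the $S_i$ are planes or that $|w|\le C\varepsilon_i$. Let $E_1,E_2$ be orthonormal frames of $S_i$ converging smoothly to a constant frame, and extend them by $\pi_{S_i}$. Let $\sigma_{jk}$ be a weak limit of $\varepsilon_i^{-2}\langle E_j^\perp,E_k^\perp\rangle\mu_i$. Then the trace-free part of $\sigma$ is divergence-free, hence smooth. If $\sigma_{22}=0$, then $\sigma_{11}$ is locally constant.*

2. *Suppose $Y+Z\le C\varepsilon_i^2$ on a ball centered on the axis. Put $E_y=e$ and $E_r=z/r$. Let $\sigma_{jk}$ be a weak limit of $\varepsilon_i^{-2}\Pi_\#(\langle E_j^\perp,E_k^\perp\rangle\mu_i)$ on the open half-disc. Then every compactly supported vector field $X=(g,h)$ on the half-disc satisfies*
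$$\int\Big(\tfrac12\operatorname{div}X+\frac hr\Big)\operatorname{tr}\sigma-\nabla X:\sigma=0.\tag{2.3}$$
*If $\sigma_{yy}=0$, then $r^2\sigma_{rr}$ is constant.*

*Proof.* (1) Let $X$ be a vector field on $S_i$. Lift it to a field $\tilde X$ whose flow fixes the components of $w$ in an orthonormal normal frame. This flow commutes with $\pi=\pi_{S_i}$. Hence $\operatorname{div}_T\tilde X-(\operatorname{div}X)\circ\pi$ is minus the derivative of $\log J\pi(x,T)$ along the flow.

Because $S_i$ is minimal, $J\pi-1$ and its first derivatives in $(x,T)$ vanish on the tangent planes of $S_i$. The same is then true of that derivative. Both functions converge smoothly to their counterparts for the plane $P$, so
$$\operatorname{div}_\Sigma\tilde X=\operatorname{div}X-\nabla_jX_k\langle E_j^\perp,E_k^\perp\rangle+o(\tau^2+|w|^2),$$
$$J\pi=1-\tfrac12\sum_j|E_j^\perp|^2+O(\tau^4)+o(\tau^2+|w|^2).$$
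For planes the $o$ terms are absent. Insert these expansions into $\int\operatorname{div}_\Sigma\tilde X=0$ and use Proposition 2.2. We obtain $\int\frac12\operatorname{tr}\sigma\operatorname{div}X-\nabla X:\sigma=0$, which is the Cauchy–Riemann system for the trace-free part of $\sigma$. If $\sigma_{22}=0$, then $\sigma_{12}=0$ by positivity, and so $\nabla\sigma_{11}=0$.

(2) The $\Sigma_i$ converge to a book. Put $\mathsf s_{jk}=\langle E_j^\perp,E_k^\perp\rangle$. We have exactly
$$\operatorname{div}_\Sigma(gE_y+hE_r)=\operatorname{div}X-\nabla X:\mathsf s+\frac hr\operatorname{tr}\mathsf s,\qquad J\Pi=\det(I-\mathsf s)^{1/2}.$$
Apply Proposition 2.2 on each half-plane, with $\tau_i=|T\Sigma_i-\operatorname{span}(e,z)|$ and $\pi_i=\Pi$. This gives (2.3). If $\sigma_{yy}=0$, then (2.3) reduces to $\nabla(r^2\sigma_{rr})=0$. ∎

## 3. Estimates Along a Line

### 3.1. The Stability Inequality

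**Proposition 3.1.** *Inequality (1.1) holds for every stable surface in $B_3$ and every axis through the origin.*

*Proof.* We identify a vector field $(g,h)$ on the $(y,r)$ half-plane with the field $ge+hz/r$ on $\mathbb R^N$. For compactly supported fields $X$ and $W$, stability and stationarity give $\int q\ge0$, where
$$q=|(D_\Sigma X)^\perp|^2+2\det(D_\Sigma X)^\top-\operatorname{div}_\Sigma W .$$
Choose $f\in C_c^\infty(-2,2)$ with $f'=1$ on $[-1,1]$. Choose $\chi\in C_c^\infty[0,2)$ with $\chi=1$ on $[0,1]$. On the half-plane, set
$$X=(f\chi,\ f'r\chi),\qquad W=X\operatorname{div}X-\nabla_XX-\big(ff'(r\chi)',\ -(ff')'r\chi\big).$$
The last field is divergence-free, so $\operatorname{div}W=2\det DX$ on the half-plane.

Suppose $r\ge1$, and regard $q$ as a function of the tangent plane $T$. It vanishes at $T_0=\operatorname{span}(e,z)$. It is also invariant under the reflection which is the identity on $T_0$ and minus the identity on $T_0^\perp$. Thus $T_0$ is a critical point, and $|q|\le C(|e^\perp|^2+|z^\perp|^2)$.

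Suppose $r\le1$. Then $X=fe+f'z$, $DX=f'I+f''z\otimes e$, and $W=2f'^2z$. We use $\operatorname{div}_\Sigma z=1+|e^\perp|^2$ and $z^\top\cdot e=-z^\perp\cdot e^\perp$ to compute
$$q=-2f'^2|e^\perp|^2+2f'f''z^\perp\cdot e^\perp+f''^2|z^\perp|^2|e^\top|^2\le-f'^2|e^\perp|^2+2f''^2|z^\perp|^2 .$$
Integrating proves (1.1). ∎

### 3.2. The Inductive Statement

Put $R=100$. For a ball $B$ of radius $\rho$, define
$$\mathcal Y(B)=\min_{|e|=1}\rho^{-2}\int_{RB}|e^\perp|^2,\qquad\mathcal E(B)=\inf\rho^{-2}\int_{RB}\big(|e^\perp|^2+\rho^{-2}|z^\perp|^2\big).$$
The infimum is over all axes, so $\mathcal Y\le\mathcal E\le C$.

A *reference* $S$ for $B$ is one of the following two objects.

- A minimal graph of slope at most a fixed small constant, over a disc of radius $2R\rho$ centered below the center of $B$, such that
$$\alpha(B,S):=\rho^{-1}\sup_{\Sigma\cap RB}\operatorname{dist}(\cdot,S)\le1 .$$
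We then put $\kappa_S=|A_S|\circ\pi_S$.
- The empty set, for which we put $\alpha=1$ and $\kappa_S=0$.

Given exponents with $p-1,a,b\in(0,\frac1{16}]$, set
$$G(B,S)=\int_B(|A|-\kappa_S)_+^p,\qquad\Phi(B,S)=\rho^{2-p}\,\mathcal E^b\,(\alpha\mathcal Y)^a .$$
Let $H(\Theta;p,a,b)$ be the following statement. *There is a constant $K$ such that $G(B,S)\le K\Phi(B,S)$ whenever $\Sigma$ is stable in a neighborhood of $\overline{RB}$ and has density ratios at most $\Theta$ in $RB$.*

**Theorem 3.2.** *For every $\Theta$ there are exponents for which $H(\Theta;p,a,b)$ holds.*

Let $B'$ be a ball centered in $2B$, of radius $\lambda\rho$ with $\lambda\le1/R$. It inherits a reference from $B$: we restrict $S$, or take the empty set if $\alpha>\lambda$. The quantities $\mathcal E,\mathcal Y,\alpha$ grow at most by the factors $\lambda^{-4},\lambda^{-2},\lambda^{-1}$. With the inherited reference we therefore have
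$$\Phi(B')\le\lambda^{2-p-4b-3a}\Phi(B)\le\lambda^{1/2}\Phi(B).\tag{3.1}$$

**Standing assumption.** Until the end of Section 4 we fix $\Theta_0\ge1$ and assume $H(\Theta;p_0,a_0,b_0)$ for all $\Theta<\Theta_0$. We put $\beta=a_0/2$ and $\gamma=\beta/4$, and we consider only $1\le p\le\min(p_0,1+\beta/8)$. All surfaces are stable and have density ratios at most $\Theta_0+\delta$, with $\delta$ sufficiently small. Along sequences, $\delta\to0$.

By Hölder's inequality, a surface with density ratios at most $\Theta_0-\eta$ satisfies
$$G(B,S)\le C_\eta\,\rho^{2-p}(\alpha\mathcal Y)^\beta.\tag{3.2}$$

Call $x\in\Sigma$ *$\eta$-thin at scale $t$* if $\mu(\Sigma_{x,t})\le(\Theta_0-\eta)\pi t^2$. By monotonicity, $x$ is then $\eta$-thin at all smaller scales, and $\Sigma_{x,t}$ has density ratios at most $\Theta_0-\eta/2$ in $B_{c\eta t}(x)$.

Let $F$ be a set of such points which is covered by $n$ balls of radius $t$. Suppose that $\int|e^\perp|^2\le Y_0$ over the $t$-neighborhood of $F$. Cover $F$ by $C_\eta n$ balls $B'$ of radius $c_\eta t$, such that the balls $2RB'$ have bounded overlap. At most $C$ components of $\Sigma\cap2RB'$ meet $F\cap B'$, and (3.2) applies to each of them. Summing with Hölder's inequality gives
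$$\int_F|A|^p\le C_\eta\,n^{1-\beta}\,t^{2-p-2\beta}\,Y_0^\beta.\tag{3.3}$$
If $F\subset B_2$, $t\le1$, and $S$ is a reference for $B_1$, the same covering gives
$$\int_F(|A|-\kappa_S)_+^p\le C_\eta\,n\,t^{2-p-3\beta}\big(\alpha(B_1,S)\,\mathcal Y(B_1)\big)^\beta.\tag{3.4}$$

### 3.3. Almost Cylindrical Surfaces

**Lemma 3.3.** *Suppose $\Sigma_i\to V$ in $B_{4\rho}$ and $Y(0,4\rho)\to0$. If no point of $B_\rho$ has density $\Theta_0$, then in $B_\rho$ the varifold $V$ is a sum of planes parallel to $e$. Otherwise, in $B_{2\rho}$ it is a book whose axis is parallel to $e$ and meets $B_\rho$.*

*Proof.* By monotonicity, $V$ is a cone about any point of density $\Theta_0$. This gives the second statement.

In the first case, (3.2) with $p=1$ shows that $\int|A|\to0$ locally in $B_\rho$. For smooth $\phi$ on the Grassmannian,
$$\Big|\int\phi(T\Sigma_i)\operatorname{div}_\Sigma X\Big|\le C\int|A||X|\to0 .$$
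So the segments of the cross-section of $V$ with any one direction form a stationary varifold by themselves. They therefore continue as straight lines with constant multiplicity. ∎

**Lemma 3.4.** *There are $C,\varepsilon_0>0$ and $\theta\in(0,1)$ such that the following hold for surfaces in the balls concerned.*

1. *If $x$ lies on the axis through $0$ and $0<s\le d:=1-|x|$, then*
$$Z(x,s)\le Cd^{-2}s^{-1/10}\big(Z(0,1)+Y(0,1)\big).$$

2. *Suppose $Z(x,2s)\le2Z(x,s)$, $Z(x,s)\le\varepsilon_0s^2$, and $Y(x,2s)\le\varepsilon_0Z(x,s)$. Then $Z(x,s/2)\ge2^{-\gamma/2}Z(x,s)$.*

3. *Let $P$ be a plane containing $e$, and put $D(x,s)=\int_{B_s(x)}|T\Sigma-P|^2$. Then $D(x,\theta s)\le\theta D(x,s)+CY(x,s)$.*

*Proof.* (1) Let $W$ be the supremum of $d^2(s/d)^{1/10}Z(x,s)$ over the admissible $x$ and $s$. Suppose $W/(Z(0,1)+Y(0,1))\to\infty$ along a sequence. At points where $W/2$ is attained we must have $s/d\to0$. Rescale $B_s(x)$ to $B_1$, and put $\varepsilon_i^2=Z(0,1)$. On every bounded set we then have $Y=o(\varepsilon_i^2)$, and
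$$Z(x',s')\le4s'^{-1/10}\varepsilon_i^2\tag{3.5}$$
for $x'$ on the axis.

If $\varepsilon_i\not\to0$, Lemma 3.3 shows that the limit is a finite sum of planes or half-planes parallel to $e$. On each of them $z^\perp$ is constant. Letting $s'\to\infty$ in (3.5) shows that these constants vanish, contradicting $\varepsilon_i\not\to0$.

If $\varepsilon_i\to0$, then (3.5) gives $\int_{\{r<s'\}}|z^\perp|^2\le Cs'^{9/10}\varepsilon_i^2$ on bounded sets. By Lemma 2.3(2), $\varepsilon_i^{-2}\Pi_\#(|z^\perp|^2\mu_i)$ therefore converges to a constant multiple of Lebesgue measure on the closed half-plane. Letting $s'\to\infty$ in (3.5) shows that the constant is zero. This contradicts the definition of $\varepsilon_i$.

(2) Take $s=1$, and argue by contradiction with $\varepsilon_0\to0$ and $\varepsilon_i^2=Z(x,1)$. By (1) and Lemma 2.3(2), the same normalized measures converge to a constant multiple of Lebesgue measure. Hence $Z(x,\frac12)/Z(x,1)\to1$.

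(3) Take $s=1$ and a sequence with $Y(x,1)=o(D(x,1))$. It suffices to show that $\limsup D(x,\theta)/D(x,1)\le C\theta^2$ for $\theta\le\frac18$. If $D(x,1)\not\to0$, this follows from Lemma 3.3, because the tilt is constant on each plane or half-plane of the limit. If $D(x,1)\to0$, the limit is a sum of planes parallel to $P$, and we apply Lemma 2.3(1) near each of them. ∎

### 3.4. Removing a Ball

The next proposition treats a ball in which $\Sigma$ is much closer to a cylinder than to any book.

**Proposition 3.5.** *There is $\varepsilon_1>0$ with the following property. Let $L\ge8$ be a power of $2$, let $\Sigma$ be a surface in $B_{2L}$, and put $Y_0=Y(0,2L)$. Suppose that every $x\in\Sigma\cap B_{1/2}$ satisfies*
$$Y_0\le\varepsilon_1Z(x,1),\qquad Z(x,L)\le L\,Z(x,1).$$
*Then there are finitely many balls $B_{r_j}(x_j)$, centered in $B_1$, such that $\sum r_j^{1/2}\le\frac14$ and*
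$$\int_{B_{1/2}\setminus\bigcup B_{r_j}(x_j)}|A|^p\le CY_0^{\beta/4}.$$

*Proof.* We may assume $Y_0>0$. Call $x'\in B_1$ *exceptional* if $Y(x',t)>MY_0t^\gamma$ for some $t\in[Y_0,2]$. By Vitali's lemma, the exceptional points are covered by balls $B_{r_j/2}(x_j)$ with $r_j\ge Y_0$ and $\sum r_j^\gamma\le10/M$. Take $M=40$. Then $\sum r_j^{1/2}\le\frac14$, and the number $J$ of these balls is at most $Y_0^{-\gamma}$.

Let $x\in\Sigma\cap B_{1/2}$ lie outside the balls $B_{r_j}(x_j)$. Let $d(x)$ be its distance from $\bigcup B_{r_j/2}(x_j)$, and abbreviate $Z(s)=Z(x,s)$. The scales chosen below are powers of $2$, and "thin" means $\eta$-thin for a fixed $\eta>0$.

*Step 1: the defect $Z$ persists.* Let $s_0\in[1,L/2]$ be the smallest scale with $Z(2s_0)\le2Z(s_0)$. It exists by hypothesis, and $Z(s)\ge Z(1)$ for $1\le s\le s_0$.

Starting from $s_0$, apply Lemma 3.4(2) repeatedly until the first scale $s_1$ with $Z(s_1)>\varepsilon_0s_1^2$. At the scales $s'\le s\le1$ reached in this way,
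$$Z(s')\ge(s'/s)^{\gamma/2}Z(s),\qquad Y(x,2s)\le2MY_0s^\gamma\le2M\varepsilon_1Z(s).\tag{3.6}$$
So the hypotheses of the lemma are reproduced if $\varepsilon_1$ is small. Since $Z(s)\le Cs^2$, the iteration stops, and $s_1\ge Y_0^{2/3}$.

At scale $s_1$ we have $Y\le Z/4$. Since $z=x'-x-ye$ at a point $x'$, it follows that
$$s_1^{-4}\int_{B_{s_1}(x)}|(x'-x)^\perp|^2\,d\mu(x')\ge\varepsilon_0/4 .$$
The ball $B_{cs_1}(x)$ contributes at most $Cc^4$ to the left side. By the monotonicity formula, the density ratio drops by a definite amount between $s_1$ and $cs_1$. Hence $x$ is thin at scale $cs_1$.

*Step 2: a stopping scale.* Put
$$W(x,s)=\min\Big\{\int_{B_s(x)}|v^\perp|^2:\ v\perp e,\ |v|=1\Big\}.$$
Let $s(x)$ be the largest $s\le1$ such that either $s\le s_1$ or $Z(s)\ge2^{-10}W(x,s/4)$. Then $s(x)\ge Y_0^{2/3}$. We claim that $\{x:s(x)\le s\}$ is covered by $C/s$ balls of radius $s$.

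Let $x,x'$ be two points of this set at distance $d\in[s,\frac18]$. Choose a scale $s'\in[4d,8d)$, and let $v$ be the component of $x-x'$ orthogonal to $e$. The set $U=B_{s'}(x)\cap B_{s'}(x')$ contains both $B_{s'/4}(x)$ and $B_{s'/4}(x')$. If $W$ denotes the larger of $W(x,s'/4)$ and $W(x',s'/4)$, then
$$|v|^2W\le\int_U|v^\perp|^2\le2s'^2\big(Z(x,s')+Z(x',s')\big)<2^{-8}s'^2W .$$
Thus $|v|<d/2$, so the $y$-coordinates of $x$ and $x'$ differ by at least $d/2$. The claim follows.

*Step 3: $x$ is thin at scale $c\min(s(x),d(x))$.* Put $s=s(x)$ and $\rho=\vartheta s$, where $\vartheta$ is a small constant. If $\rho\le s_1$, the claim follows from Step 1.

Otherwise $Z(s)\ge2^{-10}W(x,s/4)$, so there is a plane $P$ containing $e$ with $D(x,s/4)\le CZ(s)$. At a non-exceptional point $x'\in B_\rho(x)$, iteration of Lemma 3.4(3) gives
$$D(x',t)\le C\frac tsZ(s)+CY_0t^\gamma\qquad(0<t\le s/8).$$
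For $t\le Y_0$ we have simply used $D\le Ct^2$.

Let $w$ be the height over the plane $x+P$, and let $\mathcal I$ be as in Lemma 2.1 with $t=\min(\rho,d(x))$. The integral defining $\mathcal I$ is at most $C\sum D(x',t')^{1/2}$, summed over the scales $t'\le\rho$. By (3.6),
$$\mathcal I^2+D(x,2\rho)\le C(\vartheta^{1/2}+\varepsilon_1)Z(\rho).\tag{3.7}$$

On $B_{2\rho}(x)$ we have $|z^\perp-w|\le C\rho|T\Sigma-P|$. Also $Z(2\rho)\le2Z(\rho)$, and $|w|^2$ is subharmonic. Therefore
$$\rho^{-2}\int_{B_\rho(x)}|w|^2\ge\tfrac12Z(\rho),\qquad\sup_{B_\rho(x)}|w|^2\le CZ(\rho).$$
So for $h=c_1Z(\rho)^{1/2}$, the set $\{|w|>2h\}$ has area at least $c_1\rho^2$ in $B_\rho(x)$. Here $c_1>0$ is independent of $\vartheta$ and $\varepsilon_1$. If $\vartheta,\varepsilon_1,\delta$ are small, then (3.7) and Lemma 2.1(2) show that $x$ is thin at scale $\min(\rho,d(x))$.

*Step 4: summation.* The points with $s(x)=s\le d(x)$ are covered by $C/s$ balls of radius $s$. The points with $d(x)<s(x)$ and $d(x)\in[s,2s)$ are covered by $CJ$ such balls. By (3.3), the integral to be estimated is at most
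$$C\sum_{s\ge Y_0^{2/3}}s^{1-p-\beta}Y_0^\beta+CJ\sum_{s\le1}s^{2-p-2\beta}Y_0^\beta\le CY_0^{\beta/4}.\qquad∎$$

### 3.5. Covering the Axis of a Book

Consider surfaces $\Sigma_i$ in $B_R$, references $S_i$ for $B_1$, and exponents $p_i,a,b$. Write $\mathcal Y_i,\mathcal E_i,\alpha_i,\Phi_i$ for the quantities attached to $B_1$, and assume $\Phi_i>0$.

**Definition 3.6.** A set $U$ *has cost at most $q$* if, for all large $i$, there are finitely many balls $B'$, centered in $B_2$ and of radius at most $1/R$, with references $S'$, such that
$$\sum\Phi(B',S')\le q\,\Phi_i,$$
$$\int_{U\setminus\bigcup B'}(|A|-\kappa_{S_i})_+^{p_i}+\sum\int_{B'}(\kappa_{S'}-\kappa_{S_i})_+^{p_i}\le C\Phi_i .$$
The constant $C$ may depend on the sequence, but not on $i$.

Costs add under finite unions. By (3.1), a ball of radius $\rho\le1/R$ has cost at most $\rho^{1/2}$.

Let $e=e_i$ attain $\mathcal Y_i$. Let $\ell_i$ be axes in this direction which converge to a line $\ell$ meeting $\bar B_1$. Let $x_0$ be the point of $\ell_i$ nearest the origin, and put $B^*=B_{10}(x_0)$. We call $\Sigma_i$ a *book sequence* if the following hold.

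- **(B1)** $\mathcal E_i+Z(x_0,10)=o(\alpha_i^2)$.
- **(B2)** There are Euclidean norms $\|v\|_i\ge c\alpha_i|v|$ on the orthogonal complement of $e$ such that, whenever $\|v_i\|_i=1$, the measures $\Pi_\#(|v_i^\perp|^2\mu_i\llcorner B^*)$ converge to Lebesgue measure on the half-disc.

**Proposition 3.7.** *There are $a,b>0$ with $2a+b\le\beta/4$, depending only on $N$ and the standing assumption, with the following property. For every book sequence with $p_i\to1$, along a subsequence some neighborhood of $\ell\cap\bar B_1$ has cost less than $1$.*

*Proof.* Put $\varepsilon_i=\mathcal E_i^{1/2}$.

*Step 1: choice of the axis.* Take a line with direction $e'$ which attains $\mathcal E_i$ up to a factor $2$, and let $x'$ be its point nearest the origin. Then $\int_{B_R}|(x-x')^\perp|^2\le C\varepsilon_i^2$. By (B1) and (B2), every vector $u$ satisfies
$$|u-(u\cdot e)e|\le C\alpha_i^{-1}\|u^\perp\|_{L^2(B^*)}+o(1)|u| .$$
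Apply this to $u=e'$ and to $u=x'-x_0$. Since $x'\perp e'$, we find that $x'$ stays bounded and $\operatorname{dist}(x',\ell_i)\to0$.

Translate $\ell_i$ so that it passes through $x'$. This preserves (B2), and now
$$Y(x_0,10)\le\mathcal Y_i\le\varepsilon_i^2,\qquad Z(x_0,10)\le C\varepsilon_i^2 .$$
This constant, and those in Steps 2–4, do not depend on the sequence.

*Step 2: the translation part.* Let $v^1,\dots,v^{N-1}$ be orthonormal for $\|\cdot\|_i$, so that $\varepsilon_i|v^j|\to0$. Form the Gram matrix of the normal fields $e^\perp/\varepsilon_i$, $z^\perp/\varepsilon_i$ and $(v^j)^\perp$. Multiply it by $\mu_i$, push it forward by $\Pi$, and pass to the limit.

The result is a nonnegative matrix of measures, whose block for the $v^j$ is the identity. Denote by $k$ and $l$ the entries pairing the $v^j$ with $e$ and with $z$. They are $\mathbb R^{N-1}$-valued functions with $L^2$ norm at most $C$. For $r>0$, let $\sigma$ be as in Lemma 2.3(2).

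Let $n_i$ have components $\varepsilon_i^{-1}\Pi_\#((v^j\cdot E_r)\mu_i)$. Test stationarity with the fields $(v^j\cdot E_r)\varphi E_y$ and $(v^j\cdot E_r)\varphi E_r$, where $\varphi(y,r)$ is supported in $\{r>0\}$. The terms quadratic in $e^\perp,z^\perp$ are $O(|v^j|\varepsilon_i^2)=o(\varepsilon_i)$. We obtain, in the sense of distributions,
$$\partial_yn_i\to-k/r,\qquad\partial_rn_i\to-l/r^2 .$$

Next test with $\varphi v^j$, where now we require only that $\varphi_r=0$ near $r=0$. This gives
$$\int\varphi_r(n_i-l/r)-\varphi_yk\to0 .$$
Choosing $\int\varphi_r\ne0$ controls the additive constant in $n_i$, so $n_i$ converges to some $n$. The function $\xi=rn$ satisfies
$$k=-\xi_y,\qquad l=\xi-r\xi_r,\qquad\int\nabla\xi\cdot\nabla\varphi=0 .$$
Replace $\varphi$ by $\varphi_y$ to get $\int k\Delta\varphi=0$. Since $k\in L^2$, this extends by approximation to all $\varphi$ which are even in $r$. So the even extension of $k$ is harmonic. Moreover $\nabla l=(rk_r-k,\,-rk_y)$. Within distance $s$ of a point $(y_0,0)$ with $|y_0|\le1$, we therefore have
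$$|k-k_0|\le Cs,\qquad|l-l_0+(y-y_0)k_0|\le Cs^2,\tag{3.8}$$
where $k_0,l_0$ are the values at $(y_0,0)$.

Since $\operatorname{div}(r^2\nabla n)=0$, the tensor $r^2\nabla n\otimes\nabla n$ satisfies (2.3). Hence so does
$$\sigma'=\sigma-r^2\nabla n\otimes\nabla n .$$
This tensor is nonnegative, being a Schur complement in the limiting Gram matrix. By Lemma 3.4(1), the entry for $(z,z)$ gives no mass to the axis, and a square of side $t$ resting on the axis has $r^2\sigma'_{rr}$-mass at most $Ct^{2-1/10}$.

We will fix a small $s$ and then a much smaller $t$, such that $1/s$ and $1/t$ are multiples of $20$. The two cases below depend on whether
$$t^{-1}\int_{\{|y|\le1,\ r\le t\}}r^2\sigma'_{rr}\le t^{1/5}.\tag{3.9}$$

*Step 3: decay when (3.9) holds.* Put $s_0=10Rs$. Let $\phi(r)$ be a smoothing of $\min\big(1/r,\ s_0^{-1}(r/s_0)^{19/10}\big)$ with $-1\le r\phi'/\phi\le\frac{19}{10}$. Let $\psi(y)$ be a cutoff supported in $(-1,1)$ and equal to $1$ on $[-0.95,0.95]$.

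Use (2.3) for $\sigma'$, with $g=0$ and $h=\psi^2\phi$, cut off in $t/2\le r\le t$ and in $1\le r\le2$. Between these two regions the integrand is
$$\psi^2\Big[\Big(\frac\phi r+\frac{\phi'}2\Big)\sigma'_{yy}+\Big(\frac\phi r-\frac{\phi'}2\Big)\sigma'_{rr}\Big]-2\psi\psi'\phi\,\sigma'_{yr}\ \ge\ \frac{\psi^2\phi}{40r}\operatorname{tr}\sigma'-C\sigma'_{yy}.$$
The outer cutoff contributes at most $C$. By (3.9), the inner cutoff contributes at most $C(s)t^{1/10}$. For $r\le s_0$ we have $\phi/r\ge cr^2/s_0^4$. Also $\int_{\{|y|\le1,\,r<t\}}r^2\operatorname{tr}\sigma'\le Ct^{9/10}$. If $t$ is small depending on $s$, we conclude that
$$\int_{\{|y|\le0.95,\ r\le s_0\}}r^2\operatorname{tr}\sigma'\le Cs^4.\tag{3.10}$$

Divide $[-1,1]$ into $1/s$ intervals of length $2s$. Let $B'$ be a ball of radius between $s$ and $2s$, centered at the midpoint $y_0$ of one of them, with $|y_0|\le0.9$. Identify $k_0$ and $l_0$ with vectors by means of the basis $v^j$. Choose a new axis, passing through $x_0+y_0e+\varepsilon_il_0$ with direction $e-\varepsilon_ik_0$. It converges to $\ell$, and the associated fields satisfy
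$$\tilde e^\perp=(1+o(1))(e-\varepsilon_ik_0)^\perp,$$
$$\tilde z^\perp=\big(z-\varepsilon_il_0+\varepsilon_i(y-y_0)k_0\big)^\perp+o(1)\tilde e^\perp .$$

Apply Proposition 3.1 to the new axis at scale $3Rs$. Its right side contains $|\tilde e^\perp|^2$ only with the weight $|\tilde z|^2$, so concentration on the axis does not contribute. By (3.8),
$$\limsup_i\frac{\mathcal E(B')}{\mathcal E_i}\le Cs^{-4}\int_{\{|y-y_0|\le s_0,\ r\le s_0\}}r^2\operatorname{tr}\sigma'+Cs^2 .$$
By (3.10), the average of the right side over these balls is at most $Cs$. For the remaining tenth of the balls, the ratio is at most $s^{-4}$.

Now take all the radii equal to $(1+\eta)s$, with $\eta>0$ small. By concavity, and since $p_i\to1$, a neighborhood of $\ell\cap\bar B_1$ has cost at most
$$(1+2\eta)\,s^{-3a}\big(0.9\,(Cs)^b+0.1\,s^{-4b}\big).\tag{3.11}$$
Fix $s$ so that the last factor has negative derivative at $b=0$.

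*Step 4: removal when (3.9) fails.* Divide $[-1,1]$ into $1/t$ intervals $I$ of length $2t$. The numbers $t^{-2}\int_{I\times(0,t]}r^2\sigma'_{rr}$ are at most $Ct^{-1/10}$, and their average exceeds $t^{1/5}$. So at least $ct^{-7/10}$ of them exceed $t^{1/5}/2$.

Let $L$ be a power of $2$ comparable to $t^{-2/5}$. The balls of radius $8Lt$ about the midpoints have overlap at most $CL$. Along a subsequence, the midpoint $x_I$ of one of these intervals therefore satisfies
$$Y(x_I,8Lt)\le Ct^{3/10}\varepsilon_i^2 .$$

Let $x\in B_{2t}(x_I)$, and let $v$ be its $z$-coordinate. Then $B_{4t}(x)\supset B_{2t}(x_I)$. Since $\sigma'$ is a Schur complement, it bounds $\varepsilon_i^{-2}|(z-v)^\perp|^2$ from below in the limit, uniformly in $v$. For large $i$ this gives
$$Z(x,4t)\ge ct^{1/5}\varepsilon_i^2 .$$
By (B2) and Lemma 3.4(1),
$$Z(x,4Lt)\le C\big(t^{-1/10}\varepsilon_i^2+\|v\|_i^2\big),\qquad\|v\|_i^2\le C\big(Z(x,4t)+t^{-1/10}\varepsilon_i^2\big).$$
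Thus $Z(x,4Lt)\le Ct^{-3/10}Z(x,4t)$. Fix $t$ small enough for Step 3, and so small that Proposition 3.5 applies at scale $4t$ about $x_I$.

That proposition provides balls with $\sum(r_j/t)^{1/2}\le\frac12$. Outside them, the integral of $|A|^{p_i}$ over $B_{2t}(x_I)$ is at most $C\mathcal Y_i^{\beta/4}$. This is at most $C\Phi_i$, because $\mathcal Y_i\le\mathcal E_i\le\alpha_i^2$ and $2a+b\le\beta/4$. Cover each of the other intervals by a ball of radius $(1+\eta)t$. By (3.1), a neighborhood of $\ell\cap\bar B_1$ has cost at most
$$(1+2\eta)(1-t/2)\,t^{-4b-3a}.\tag{3.12}$$

Finally choose $b$, then $a$, then $\eta$, so small that both (3.11) and (3.12) are less than $1$. ∎

## 4. Estimates Near a Multiple Plane

We keep the notation of Section 3.5, and the exponents $a,b$ of Proposition 3.7. In this section constants may depend on the sequence.

**Proposition 4.1.** *Suppose that $p_i\to1$ and that $\Sigma_i\to Q|P|$ in $B_{R/2}$, where the plane $P$ meets $\bar B_1$. Then along a subsequence $\bar B_1$ has cost less than $1$.*

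If $\alpha_i\not\to0$, this is immediate. We cover $\bar B_1$ by balls of radius $1/R$ with reference $P$, for which $\alpha\to0$. So assume $\alpha_i\to0$. Then $S_i\to P$ smoothly.

### 4.1. The Blow-Up

**Lemma 4.2.** *There are minimal graphs $S_i'\to P$ over $P\cap B_{R/4}$ with the following properties in $B_{R/5}$. Here $w$ and $E_j$ refer to $S_i'$.*

1. *$|w|\le C\alpha_i$, and both $\alpha_i^{-1}w\,\mu_i$ and $\alpha_i^{-1}E_j^\perp\mu_i$ tend weakly to zero.*
2. *$|A_{S_i'}|^2\le C\mathcal Y_i$ and $(\kappa_{S_i'}-\kappa_{S_i})_+\le C\min(\alpha_i,\mathcal Y_i^{1/2})$. If $\mathcal Y_i=o(\alpha_i^2)$, then $S_i'$ is a plane parallel to $e_i$.*
3. *The Gram matrix of $(w^\perp,E_1^\perp,E_2^\perp)/\alpha_i$, multiplied by $\mu_i$, converges to*
$$\mathbf M=\begin{pmatrix}f&-\frac12\nabla f\\-\frac12\nabla f&\sigma\end{pmatrix}\ge0 .$$
*The function $f$ is bounded, $\Delta f=2\operatorname{tr}\sigma$, and the trace-free part of $\sigma$ is divergence-free.*

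*Proof.* First consider any minimal graphs converging to $P$ with $|w|\le C\alpha_i$. By (2.1), $\int\tau^2\le C\alpha_i^2$ locally. Let $w^j$ be the components of $w$ in a normal frame. The function $\operatorname{tr}_TD^2w^j$ vanishes on the tangent planes of the graph, by minimality, and it tends smoothly to zero. Hence $\Delta_\Sigma w^j=o(1)(\tau+|w|)$.

It follows that $u=\lim w\mu_i/(Q\alpha_i)$ is harmonic, and that $f=\lim|w|^2\mu_i/\alpha_i^2$ satisfies $\Delta f=2\operatorname{tr}\sigma$. Testing stationarity with $\varphi w^kE_j$ and with $\varphi|w|^2E_j$ gives
$$\alpha_i^{-1}E_j^\perp\mu_i\to-Q\partial_ju,\qquad\alpha_i^{-2}\langle w,E_j^\perp\rangle\mu_i\to-\tfrac12\partial_jf .$$
Together with Lemma 2.3(1), this proves (3). It also proves (1), once we arrange $u=0$.

On $S_i$, the normal part of $e_i$ is a Jacobi field. By Proposition 2.2(2), its squared $L^2$ norm is locally at most $C(\mathcal Y_i+\alpha_i^2)$. Its derivative is $-A_{S_i}(\cdot,e_i^\top)$, which determines the trace-free tensor $A_{S_i}$. So this field and $A_{S_i}$ are both bounded pointwise by $C(\mathcal Y_i+\alpha_i^2)^{1/2}$.

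If $\mathcal Y_i\ge c\alpha_i^2$, the implicit function theorem gives a minimal graph $S_i'$ which differs from $S_i$ by $\alpha_iu+o(\alpha_i)$ in $C^3$. It has the required properties.

If $\mathcal Y_i=o(\alpha_i^2)$, then $S_i$ lies within $C\alpha_i$ of a plane parallel to $e_i$. Relative to this plane, $u$ is harmonic and constant in the direction $\lim e_i$, hence affine. We let $S_i'$ be the graph of $\alpha_iu$ over this plane. ∎

We take the upper semicontinuous representative of the subharmonic function $f$. The next lemma applies Almgren's frequency function to a limit whose energy is a measure, as is also done in [HS23].

**Lemma 4.3.** *If $f\not\equiv0$, then $\{f=0\}=F_0\cup F_1$, where $\mathcal H^{1/2}(F_0)=0$ and $F_1$ lies in countably many Lipschitz graphs. At each point of $F_1$ there are orthonormal coordinates, centered there, and $c>0$ such that, weakly as $\rho\to0$,*
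$$\rho^{-2}f(\rho\,\cdot)\to cx_1^2,\qquad\sigma(\rho\,\cdot)\to c\,e_1\otimes e_1.\tag{4.1}$$

*Proof.* Let $h(\rho)$ be the mean of $f$ on the circle of radius $\rho$ about a point $x$, and let $m(\rho)$ be the $\operatorname{tr}\sigma$-mass of the enclosed disc. We compute formally; a radial cutoff justifies the computation.

The equation for $f$ gives $\rho h'=m/\pi$. The stress identity gives $m'=2\int_{\partial B_\rho}\sigma(\nu,\nu)$. Since $\mathbf M\ge0$, the Cauchy–Schwarz inequality shows that the frequency $m/(2\pi h)$ is nondecreasing. It is constant, equal to $\lambda$, only if $(\lambda,x'-x)$ lies in the kernel of $\mathbf M$ at each $x'$. Monotonicity also implies $h>0$. Let $\lambda(x)$ be the limit of the frequency as $\rho\to0$.

Suppose $f(x)=0$ and $\lambda(x)=0$. For small $\rho$,
$$\rho^{1/4}\le h(\rho)=\frac1\pi\int_0^\rho\frac{m(t)}t\,dt .$$
Hence $\limsup t^{-1/2}m(t)=\infty$, and such points form an $\mathcal H^{1/2}$-null set. We let $F_0$ consist of these points and of the zeros of $f$ which are strict local maxima of $\lambda$. The latter are countable.

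Let $x$ be any other zero. There are points $x_j\to x$, distinct from $x$, with $\lambda(x_j)\ge\lambda(x)>0$. Blow up at the scales $|x_j-x|$, normalizing by $h$. The limit is nonzero, and it has constant frequency $\lambda(x)$ about the origin. By upper semicontinuity and monotonicity, it has the same constant frequency about a unit vector $e_2$. So $(0,e_2)$ lies in the kernel of its matrix $\mathbf M$. The limit is therefore $(cx_1^2,\ c\,e_1\otimes e_1)$, and $\lambda(x)=1$.

In particular $h(\rho)\ge\rho^{5/2}$ for small $\rho$, and $h(\rho)/\rho^2$ is monotone. The trace-free part of $\sigma$ is smooth and has a nonzero blow-up. So it does not vanish at $x$, and $h(\rho)/\rho^2$ has a positive limit.

All blow-ups at $x$ thus have the same constant trace-free part and the same mass. One of them has rank one, so it has the least trace compatible with that trace-free part. Hence all of them agree, which is (4.1).

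Finally, $\lambda=1$ on $F_1$. The argument above then shows that points of $F_1$ can approach $x$ only in the directions $\pm e_2$. A set with a tangent line at each of its points lies in countably many Lipschitz graphs. ∎

### 4.2. Proof of Proposition 4.1

By Lemma 4.2(2), we may use $S_i'$ as the reference on any fixed finite family of balls in Definition 3.6.

If $f\equiv0$, then (2.1) gives $|w|=o(\alpha_i)$. Covering $\bar B_1$ by balls of radius $1/R$ with reference $S_i'$ finishes the proof. Assume from now on that $f\not\equiv0$.

*Step 1: every compact subset of $\{f>0\}\cap\bar B_1$ has a neighborhood of arbitrarily small cost.*

Call $x'\in B_2$ exceptional if $\int_{B_t(x')}|\nabla w|^2>M\alpha_i^2t^\gamma$ for some $t\in[\alpha_i^2,1]$. These points are covered by balls $B_{r_j/2}(x_j)$ with $\sum r_j^\gamma\le C/M$, and there are $J\le C\alpha_i^{-2\gamma}$ of them. By (3.1), the balls $B_{r_j}(x_j)$ contribute at most $C/M$ to the cost. Fix $M$ large.

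Let $f(x)>0$. The mean of $f$ over any disc about $x$ is at least $f(x)$. By Lemma 4.2(1), there is $c_1=c_1(x)>0$ such that, for any fixed small $\rho$, all large $i$ and every constant $w_0$,
$$\mu_i\big(B_{\rho/2}(x)\cap\{|w-w_0|>2c_1\alpha_i\}\big)\ge c_1\rho^2 .$$
At a non-exceptional point, the integral in Lemma 2.1 is at most $CM^{1/2}\rho^{\gamma/2}\alpha_i+C\alpha_i^2$.

Choose $\rho$ small, and apply Lemma 2.1(2) with $h=c_1\alpha_i$. Every point of $\Sigma_i\cap B_{\rho/2}(x)$ outside the balls $B_{r_j}(x_j)$ is then $\eta$-thin at scale $\min(\rho,d)$. Here $d$ is its distance from $\bigcup B_{r_j/2}(x_j)$, and $\eta>0$ is independent of $i$.

Finitely many of the balls $B_{\rho/2}(x)$ cover the given compact set. Sum (3.4) over the dyadic values of $\min(\rho,d)$. The remaining integral is at most
$$C(1+J)(\alpha_i\mathcal Y_i)^\beta\le C\alpha_i^{\beta/2}\mathcal Y_i^\beta\le C\Phi_i .$$

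By compactness, it now suffices to cover $\{f=0\}\cap\bar B_1$ by open sets of total cost less than $1$.

*Step 2: the case $\mathcal Y_i\ge c\alpha_i^2$.* By (3.1), the set $F_0$ can be covered at arbitrarily small total cost.

Let $x\in F_1$, and consider $B'=B_\rho(x)$ with reference $S_i'$. By (2.1) and (4.1), $\limsup_i\alpha(B',S_i')/\alpha_i\le C(x)$. Take as axis a tangent line of $S_i'$ at the point nearest $x$, with direction tending to $e_2$. Since $|A_{S_i'}|^2\le C\mathcal Y_i$, Lemma 4.2(3) gives
$$\limsup_i\frac{\mathcal E(B')}{\mathcal Y_i}\le C\rho^{-4}\int_{B_{2R\rho}(x)}\big(f-x_1\partial_1f+x_1^2\sigma_{11}+\rho^2\sigma_{22}\big)+C\rho^2 .$$
By (4.1), the right side tends to zero with $\rho$. Recall that $\mathcal Y\le\mathcal E$ and $p_i\to1$. It follows that $B_\rho(x)$ has cost $o(\rho)$.

By the Besicovitch covering theorem, the part of $F_1$ in any one Lipschitz graph can now be covered at arbitrarily small total cost. Hence so can all of $F_1$.

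*Step 3: the case $\mathcal Y_i=o(\alpha_i^2)$.* Take $E_2=e_i$, so that $\sigma_{22}=0$. Then $\sigma_{11}$ is constant, and $f$ is a nonnegative polynomial in $x_1$ with $f''=2\sigma_{11}$.

If $f$ has no zero in $\bar B_1$, we are done. Otherwise $\sigma_{11}>0$, the zero set is a line $\ell$, and $f=\sigma_{11}\operatorname{dist}(\cdot,\ell)^2$. Choose axes $\ell_i\subset S_i'$ which are parallel to $e_i$ and converge to $\ell$. By Lemma 4.2(3), $Z(x_0,10)=o(\alpha_i^2)$.

If $\mathcal E_i\ge c\alpha_i^2$, then balls of radius $1/R$ along $\ell$ have $\mathcal E(B')=o(\mathcal E_i)$, so their cost is arbitrarily small.

If $\mathcal E_i=o(\alpha_i^2)$, then (B1) holds. Write a vector orthogonal to $e_i$ as $v=v_1E_1+v''$, with $v''$ normal to $S_i'$. By Lemma 4.2(1) and (3), condition (B2) holds with
$$\|v\|_i^2=2\sigma_{11}\alpha_i^2v_1^2+2Q|v''|^2 .$$
Proposition 3.7 completes the proof. ∎

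## 5. Proof of Main Theorems

*Proof of Theorem 3.2.* Suppose that $H(\Theta;p_0,a_0,b_0)$ holds for all $\Theta<\Theta_0$. We claim that $H(\Theta_0+\delta;p,a,b)$ holds for some $\delta>0$ and some exponents. We also claim that the exponents need not change if $2\Theta_0$ is not an integer.

These claims imply the theorem. Indeed, $H$ is vacuous for $\Theta<1$. The first claim carries it past each half-integer. The second carries it, with fixed exponents, up to the next one.

If $2\Theta_0$ is an integer, take $a,b$ from Proposition 3.7 and let $p_i\downarrow1$. Otherwise keep the old exponents. Suppose that $H(\Theta_0+1/i;p_i,a,b)$ fails for every $i$. Choose $\Sigma_i$ in a neighborhood of $\bar B_R$ with $G>i\,\Phi$ on $B_1$. Let $K_i$ be the least constant such that $G(B,S)\le K_i\Phi(B,S)$ for all balls with $RB\subset B_R$ and all references.

This constant is finite, because $\Sigma_i$ is smooth. Indeed, on sufficiently small balls $\Sigma_i$ is a union of graphs of small slope. Elliptic estimates for the Jacobi field $e^\perp$, and for the difference of two minimal graphs, then give
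$$\rho\,(|A|-\kappa_S)_+\le C\min(\alpha,\mathcal Y^{1/2}).$$
Larger balls are covered by a bounded number, depending on $\Sigma_i$, of such small ones.

Thus $i\le K_i<\infty$. After rescaling a nearly extremal ball, we may assume
$$G(B_1,S_i)\ge(1-1/i)K_i\Phi_i>0 .$$
If $\bar B_1$ has cost $q<1$ along a subsequence, Minkowski's inequality gives
$$\big((1-1/i)K_i\big)^{1/p_i}\le(qK_i)^{1/p_i}+C .$$
This is impossible as $K_i\to\infty$. So it remains to show that the cost is less than $1$.

Let $\Sigma_i\to V$, and let $\mathcal T$ be the set of points of $\bar B_1$ at which $V$ has density $\Theta_0$. Every other point of $\bar B_1$ has a neighborhood in which, for large $i$, the density ratios of $\Sigma_i$ are at most some $\Theta<\Theta_0$. By the induction hypothesis, or by (3.2), a smaller neighborhood has cost zero.

If $\mathcal T$ has at most one point, we cover it by one small ball and are done. Otherwise the monotonicity formula shows that $V$ is a book in $B_{R/2}$. In particular $2\Theta_0$ is an integer.

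If $V$ is a multiple plane, Proposition 4.1 applies. If not, $\mathcal T$ lies on the axis $\ell$ of $V$, and $\alpha_i\ge c>0$. There are two cases.

- If $\mathcal E_i\not\to0$, then balls of radius $1/R$ along $\ell$ have $\mathcal E(B')\to0$. Their cost is arbitrarily small.
- If $\mathcal E_i\to0$, then $e_i$ converges to the direction of $\ell$, and (B1) holds. Condition (B2) holds with $\|v\|^2=\sum_jm_j|v^{\perp_j}|^2$, where the sum runs over the half-planes of $V$ and $m_j$ are their multiplicities. This is a norm because $V$ is not planar. So Proposition 3.7 applies.

In every case $\bar B_1$ has cost less than $1$. ∎

*Proof of Theorem 1.1.* By monotonicity, $\Sigma$ has density ratios at most $C\Lambda$ in $B_{3/2}$. Cover $B_1$ by a bounded number of balls of radius $1/(4R)$. Apply Theorem 3.2 to each of them, with the empty reference. ∎

*Proof of Corollary 1.2.* For $x\in\Sigma\cap B_1$, let $\rho(x)\le\frac14$ be the largest power of $2$ such that $\Sigma$ is stable in $B_{\rho(x)}(x)$. The surface is unstable in at most $I$ members of any disjoint family of balls. Hence $\{x:\rho(x)=\rho\}$ is covered by $C(1+I)$ balls of radius $\rho/2$ centered in this set. By the rescaled form of Theorem 1.1, each such ball contributes at most $C\rho^{2-p}$. Now sum over $\rho$. ∎

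*Proof of Corollary 1.3.* Hutchinson's compactness theorem [Hut86] says that, for $p>1$, a limit of integral curvature varifolds with bounded mass and bounded $L^p$ curvature is again such a varifold. With Corollary 1.2, this gives the first statement.

A tangent cone of $V$ is the cone over a finite geodesic network in the sphere [AA76]. Its tangent at a vertex of this network is a book, and that book is a limit of rescalings of the original surfaces. Among $I+1$ disjoint balls centered on its axis, where $I$ bounds the index, there is one in which a subsequence is stable.

By Theorem 3.2, we may apply Lemma 3.3 there with $\Theta_0$ larger than all the density ratios. So the book is a sum of planes. Every arc of the network therefore continues through every vertex with the same direction and multiplicity. The network is thus a sum of great circles. ∎
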